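# The mass of asymptotically locally hyperbolic spin manifolds is bounded from below

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the mass of a complete asymptotically locally hyperbolic spin manifold of dimension $n+1\ge3$ with scalar curvature at least $-n(n+1)$ is bounded from below in terms of the geometry at infinity alone. The conformal infinity and the spin structure are arbitrary, and horizons and further ends are allowed. In particular, a finite critical mass exists for orientable three-manifolds whose conformal infinity has genus at least two. The bound includes a Penrose term with the optimal exponent. The proof starts from the Parseval frames of spinors that Bär used to bound the total mean curvature of fill-ins. It needs no asymptotic Killing spinors.

## 1. Introduction

### 1.1 Setting

Let $(M,h)$ be a closed Riemannian manifold of dimension $n\ge2$ and volume $|M|$. On $X_0=(0,x_0)\times M$, with $x_0\le1$, we use coordinates $(x,y)$. A quantity on $X_0$ is called $O(x^a)$ if its components, and each of their iterated derivatives by $x\partial_x$ and $\partial_y$, are bounded by a constant times $x^a$. Put $V=1/x$. For a metric $b$ on $X_0$ put
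$$\rho_b=R_b+n(n+1),\qquad S=\operatorname{Hess}_bV-(\Delta_bV)\,b-V\operatorname{Ric}_b .$$
The static vacuum equations are $\rho_b=0$ and $S=0$. We call $b$ a **background** over $(M,h)$ if
$$x^2b=dx^2+h+O(x^2),\qquad |S|_b+V|\rho_b|\le Cx^{n+1/2}.\tag{1.1}$$

If $\operatorname{Ric}_h=(n-1)kh$ with $k$ constant, the standard choice is the **Birmingham–Kottler background**
$$b=\frac{dr^2}{r^2+k}+r^2h=x^{-2}\Big(\frac{dx^2}{1-kx^2}+(1-kx^2)h\Big),\qquad V=\sqrt{r^2+k}.\tag{1.2}$$

Backgrounds exist for every $h$. Indeed, take the Fefferman–Graham expansion [FG, HSS] of $h+dt^2$ through order $n+1$. Include the logarithmic term when $n$ is odd, and set the undetermined coefficient to zero. This gives a metric $b+V^2dt^2$ that satisfies the Einstein equation up to an error of norm at most $Cx^{n+2}|\log x|$, where $x=1/V$. Hence (1.1) holds. Every static boundary metric is conformal to one of the form $-dt^2+h$, so all static conformal boundaries with compact sections are covered.

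An **ALH manifold with background $b$** is a smooth, connected, complete Riemannian manifold $(X^{n+1},g)$ with compact, possibly empty, boundary. A closed subset of its interior, called *the end*, is identified with $(0,x_1]\times M$. On the end, $\gamma=g-b$ satisfies the conditions of Chruściel and Herzlich [CH]:
$$|\gamma|_b+|\nabla^b\gamma|_b=o(x^{(n+1)/2}),\qquad \int V\big(|\gamma|_b^2+|\nabla^b\gamma|_b^2\big)\,d\mu_b<\infty .\tag{1.3}$$
There may be other ends, of any kind. We always assume
$$\rho:=R_g+n(n+1)\ge0 .$$
This holds for maximal initial data with nonnegative energy density and cosmological constant $-n(n+1)/2$. The **mass** is
$$\mathfrak m=\lim_{t\to0}\int_{\{x=t\}}\mathbb U(\nu_b)\,dA_b,\qquad \mathbb U=V(\operatorname{div}_b\gamma-d\operatorname{tr}_b\gamma)+(\operatorname{tr}_b\gamma)\,dV-\gamma(\nabla^bV,\cdot),$$
where the unit normal $\nu_b$ points to infinity. The limit exists in $(-\infty,+\infty]$ by Lemma 4.3.

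We write $H$ for the mean curvature of $\partial X$, defined as the tangential divergence of the unit normal pointing into $X$.

The **enclosing area** $A$ is the infimum of the area of $\partial\Omega$ over all closed domains with corners $\Omega\subset X$ that agree with the end outside a compact set. Here $\partial\Omega$ includes $\Omega\cap\partial X$. If there are no other ends and $\partial X$ is outer-minimizing, then $A=|\partial X|$.

### 1.2 Previous results

The problem is whether $\mathfrak m$ is bounded from below once the background is fixed. The best results known to me are the following.

* **Round spheres.** Here $\mathfrak m\ge0$. This is due to Wang [Wa] and Chruściel–Herzlich [CH] in the spin case. See [CD1, HKLZ] for the removal of the spin hypothesis, and [T, §7] for certain ends modelled on quotients of spheres. In dimension three, Penrose inequalities are given in [ABKK] with a suboptimal constant and in the preprint [O] with the sharp one.
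* **Ricci-flat infinity.** Here $\mathfrak m\ge0$ if the spin structure admits asymptotic Killing spinors (see [CMT]). For tori it also holds under topological hypotheses on $X$ [AHK, GT]. Brendle and Hung [BH] proved the sharp negative bound conjectured by Horowitz and Myers [HM]. They assume $n+1\le7$ and that a projection of the end to $T^{n-1}$ extends over $X$.
* **Surfaces of genus at least two.** Lee and Neves [LN] proved a sharp lower bound for the supremum of the mass aspect. They assume that this supremum is nonpositive and that there is a horizon of the same genus. Negative mass occurs with and without horizons [CDW, CD2].
* **Other boundary metrics.** Chruściel and Wutte [CW] proved positivity of a weighted energy for $n=2,3$ when $M$ carries twistor spinors; see also [CS, R]. They note that their argument gives no information in higher genus.

For higher genus and the other remaining Einstein infinities, Chruściel, Delay and Wutte [CDW, Table 1] list the existence of a lower bound $m_{\rm crit}$ as open, with no results available apart from [LN]. The obstacle to Witten's method [Wi] is that there are in general no asymptotic Killing spinors [CMT].

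### 1.3 Results

**Theorem 1.** *Let $n\ge2$ and $0\le H_0<n$. There is $K_1=K_1(n,H_0)>0$ with the following property. For every background $b$ over a closed manifold $(M^n,h)$ there is $K_2=K_2(b,H_0)<\infty$ such that every spin ALH manifold with background $b$, with $R_g\ge-n(n+1)$ and $H\le H_0$, satisfies*
$$\frac{\mathfrak m}{|M|}\ \ge\ K_1\Big(\frac{A}{|M|}\Big)^{\frac{n+1}{n}}-K_2 .$$
*In particular $\mathfrak m\ge-K_2|M|$.*

**Theorem 2.** *Let $h$ be Einstein with $|\sec_h|\le r_0^{-2}$ and $\operatorname{inj}(M,h)\ge r_0$, and let $b$ be given by (1.2). Then one can take $K_2=C(n,H_0)\,r_0^{-n-1}$.*

Orientable three-manifolds are spin, so we obtain the following.

**Corollary 3.** *There is a universal constant $C$ with the following property. Let $X$ be an orientable ALH three-manifold with $R_g\ge-6$ and with minimal or empty boundary. Suppose its background is (1.2) over a closed hyperbolic surface $M$. Then*
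$$\mathfrak m\ge-C\,|\chi(M)|\,\max\{1,\operatorname{inj}(M)^{-3}\}.$$

The form of these bounds is optimal in three respects. The Kottler metrics
$$\frac{dr^2}{r^2+k-2mr^{1-n}}+r^2h$$
have $\mathfrak m=2nm|M|$.

1. For $k=0$ and $m>0$, their exterior regions satisfy $\mathfrak m/|M|=n(A/|M|)^{(n+1)/n}$. So the exponent of $A$ cannot be raised.
2. For $k=-1$ and $m\to-\infty$, the regions $\{r^{n-1}\ge-2m\}$ have $H=n$ and $\mathfrak m\to-\infty$. So Theorem 1 fails for $H_0=n$.
3. A Horowitz–Myers soliton with a short circle of length $\ell$ has $\mathfrak m/|M|=-\big(4\pi/((n+1)\ell)\big)^{n+1}$. So the power of $r_0$ in Theorem 2 is the right one.

We do not determine the sharp constants.

### 1.4 Method

Bär [B] bounds the total mean curvature of a spin fill-in without using any special spinor on the boundary. He takes a Parseval frame, meaning a finite family of spinors for which $\sum\phi_\beta\phi_\beta^*$ is a constant multiple of the identity. He extends each member by solving a dissipative Dirac boundary problem and then sums the Lichnerowicz identities.

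At conformal infinity the error in this argument diverges, because the frame is not parallel. We cancel the divergence by using the frame as a coordinate system. We choose it so that it embeds the spin frame bundle of $X_0$ in a cone $\mathcal C$ in a vector space. Wherever a tuple of spinors on $X$ is close to $\mathcal C$, it determines a map to $X_0$. The static equation pulled back by this map supplies a counterterm. A Hardy inequality for the distance to $\mathcal C$ pays for switching the counterterm off elsewhere. The outcome is a pointwise inequality, Proposition 5.4, valid for every metric and every tuple of spinors.

## 2. Spinor conventions

Indices $i,j,k$ run from $0$ to $n$, indices $a$ run from $1$ to $n$, and repeated indices are summed. Brackets $\langle\cdot,\cdot\rangle$ denote real parts of Hermitian products.

Let $\Sigma_0$ be the left regular representation of the complex Clifford algebra on $n+2$ generators. It carries anticommuting Hermitian involutions $c_0,\dots,c_n,\Gamma$. Every nonempty product of distinct ones is traceless. Write $\operatorname{tr}_0=\operatorname{tr}/\dim\Sigma_0$.

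The group $G=\operatorname{Spin}(n+1)$ acts faithfully and unitarily on $\Sigma_0$. An element $\omega\in\mathfrak{so}(n+1)$ acts by $\hat\omega=\frac14c(\omega e_k)c_k$. On a spin manifold with spin frame bundle $P$, let $\Sigma=P\times_G\Sigma_0$. This is a sum of ordinary spinor bundles, with Clifford multiplication $\sqrt{-1}\,c$. The involution $\Gamma$ is parallel.

A **tuple** is a section of $\Sigma^N$, or equivalently an equivariant map $P\to\mathbb V:=\Sigma_0^N$. Put
$$c_{ij}=c_ic_j-\delta_{ij},\qquad \tilde\nabla_i=\nabla_i-\tfrac12c_i .$$
For a tuple $\Phi$ and tuple-valued one-forms $\alpha,\beta$, define
$$c\alpha=c_i\alpha_i,\qquad B(\alpha,\beta)=-\langle\alpha_i,c_{ij}\beta_j\rangle=\langle\alpha,\beta\rangle-\langle c\alpha,c\beta\rangle,\qquad B(\alpha)=B(\alpha,\alpha),$$
$$w(\Phi,\alpha)=-\langle\Phi,c_{ij}\alpha_j\rangle e_i,\qquad \mathcal R\alpha=-c_{ij}(\nabla_i\alpha)_j-\tfrac n2c\alpha .$$
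We have $c_ic_{ij}=nc_j$ and $c_{ij}c_j=nc_i$. The Lichnerowicz formula reads $-c_{ij}\nabla^2_{ij}=R_g/4$. These give
$$\operatorname{div}w(\Phi,\alpha)=B(\tilde\nabla\Phi,\alpha)+\langle\Phi,\mathcal R\alpha\rangle,\qquad \mathcal R\tilde\nabla\Phi=\tfrac14\rho\,\Phi .\tag{2.1}$$
Finally put $s=|\Phi|^2$ and $J=J(\Phi)=\langle\Phi,c_i\Phi\rangle e_i$. Then
$$|J|\le s,\qquad \operatorname{div}J=(n+1)s+2\langle\Phi,c\tilde\nabla\Phi\rangle,\qquad \nabla_is=J_i+2\langle\Phi,\tilde\nabla_i\Phi\rangle .\tag{2.2}$$

## 3. A Parseval frame and its cone

The manifold $X$ induces an orientation and a spin structure on $M$. There are finitely many possibilities, so we fix one. Put
$$\theta=\tfrac12(1+H_0/n)\in(0,1).$$
Constants $C$ may depend on $n$, $\theta$, the background and the choices made in this section. They never depend on $(X,g)$, on a tuple on $X$, or on the parameter $\lambda$ of Section 5. Constants $C_n$ depend only on $n$.

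Let $Q=P_{\rm Spin}(M)\times_{{\rm Spin}(n)}G$. The bundle $\Sigma^+=\ker(c_0-1)\subset Q\times_G\Sigma_0$ over $M$ has rank $d=\frac12\dim\Sigma_0$. It carries the spin connection $\nabla^h$.

**Lemma 3.1.** *There is a finite family $\phi=(\phi_1,\dots,\phi_N)$ of sections of $\Sigma^+$ such that*
$$\sum_\beta\phi_\beta\phi_\beta^*=d^{-1}\operatorname{id}_{\Sigma^+},\qquad \sum_\beta(\nabla^h\phi_\beta)\phi_\beta^*=0,\tag{3.1}$$
*and such that the corresponding equivariant map $\Xi:Q\to\mathbb V$ is an embedding into the unit sphere.*

The first identity is Bär's condition. The second is the universal connection property of Narasimhan and Ramanan [NR]. Together they give, for every endomorphism $\mathsf E$ of the spinor bundle,
$$\langle\phi,\mathsf E\phi\rangle=\operatorname{Re}\operatorname{tr}_0\big(\mathsf E(1+c_0)\big),\qquad \langle\phi,\mathsf E\nabla^h\phi\rangle=0.\tag{3.2}$$

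*Proof.* Choose finitely many charts $(O_\alpha,y_\alpha)$ with spin frames, and nonnegative $\mu_\alpha\in C_c^\infty(O_\alpha)$ with $\sum\mu_\alpha^2=1$. In the model fibre of $\Sigma^+$, choose a finite list $\mathcal Z$ that is a union of orthonormal bases and for which the projections $zz^*$, $z\in\mathcal Z$, span the Hermitian endomorphisms.

For $\beta=(\alpha,z,a)$ put $\psi_\beta=(n|\mathcal Z|)^{-1/2}\mu_\alpha z$, using the frame over $O_\alpha$. This family satisfies the first identity. Let $\Omega_\alpha$ be the skew-Hermitian connection matrix over $O_\alpha$. Since $\sum\mu_\alpha d\mu_\alpha=0$,
$$\sum_\beta(\nabla^h\psi_\beta)\psi_\beta^*=d^{-1}\sum_\alpha\mu_\alpha^2\Omega_\alpha=\sqrt{-1}\sum_\beta\ell_\beta\,dy_\alpha^a\,\psi_\beta\psi_\beta^* .$$
Here the real functions $\ell_\beta$ are fixed linear combinations of the coefficients of $\Omega_\alpha$. Choose a constant $D>0$ with $D\ge2|\ell_\beta|$ on $\operatorname{supp}\mu_\alpha$ for all $\beta$. Replace each $\psi_\beta$ by the two sections
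$$\sqrt{\tfrac12(1\mp\ell_\beta/D)}\;e^{\pm\sqrt{-1}Dy^a_\alpha}\,\psi_\beta .$$
The first sum in (3.1) is unchanged. The second changes by $-\sqrt{-1}\sum\ell_\beta\,dy^a_\alpha\,\psi_\beta\psi_\beta^*$. So the new family $\phi'$ satisfies both identities.

Now put $\iota_\alpha=\mu_\alpha\big(\sum_{\alpha'}\mu_{\alpha'}^2(1+|y_{\alpha'}|^2)\big)^{-1/2}$. Let $\phi$ consist of all the blocks
$$\phi^\alpha=\iota_\alpha\phi',\qquad \phi^{\alpha,a}=\iota_\alpha y_\alpha^a\phi' .$$
The multipliers are real and their squares sum to $1$. Hence (3.1) persists, and $|\Xi|=1$. Where $\phi^\alpha\ne0$, the base point is recovered by
$$y^a_\alpha=\langle\phi^{\alpha,a},\phi^\alpha\rangle/|\phi^\alpha|^2\qquad\text{(no sum over }\alpha).\tag{3.3}$$
For $\mathsf g,\mathsf g'\in G$, formula (3.2) and the tracelessness of odd products give
$$|\mathsf g\,\Xi-\mathsf g'\Xi|^2=\operatorname{tr}_0\big((\mathsf g-\mathsf g')^*(\mathsf g-\mathsf g')\big).\tag{3.4}$$
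So $\Xi$ is an injective immersion of the compact manifold $Q$. ∎

Give $Q$ its connection metric $g_Q$. By the lemma, each derivative of $\Xi$ is bounded, and
$$|\Xi(q)-\Xi(q')|\ge C^{-1}\min\{1,\operatorname{dist}(q,q')\}.\tag{3.5}$$

### The model tuple

The metric $b_*=x^{-2}(dx^2+h)$ has orthonormal frames $(-x\partial_x,x\epsilon_1,\dots,x\epsilon_n)$, where the $\epsilon_a$ are $h$-orthonormal. In these frames its spin connection is
$$\nabla_0=-x\partial_x,\qquad \nabla_a=x\nabla^h_{\epsilon_a}+\tfrac12c_ac_0 .$$
Applying $(b_*^{-1}b)^{-1/2}=1+O(x^2)$ gives $b$-orthonormal frames $(e_0,\dots,e_n)$ and changes the connection coefficients by $O(x^2)$. We decrease $x_0$ if necessary. This identifies the spin frame bundle $P_0$ of $(X_0,b)$ with $(0,x_0)\times Q$.

Define
$$\Phi_0=x^{-1/2}\phi,\qquad \Theta=\tilde\nabla^b\Phi_0,\qquad v=\nabla^bV .$$
Since $c_0\phi=\phi$, we have
$$|\Phi_0|^2=V,\quad J(\Phi_0)=Ve_0,\quad v=Ve_0+O(x),\quad \Theta_0=O(x^{3/2}),\quad \Theta_a=x^{1/2}\nabla^h_{\epsilon_a}\phi+O(x^{3/2}).\tag{3.6}$$
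By (3.2), $\langle\phi,c_{ij}c_k\phi\rangle=\delta_{jk}\delta_{i0}-\delta_{ik}\delta_{j0}$ and $\langle\phi,c_{ij}\nabla^h\phi\rangle=0$. Therefore the tensor
$$Z_{ijk}:=\langle\Phi_0,c_{ij}\nabla^b_k\Phi_0\rangle-\tfrac12(\delta_{jk}v_i-\delta_{ik}v_j)\quad\text{is }O(x).\tag{3.7}$$

### The cone

Let $\mathcal C=(0,\infty)\cdot\Xi(Q)\subset\mathbb V$. The map $\Phi_0$ identifies $P_0$ with $\{\Psi\in\mathcal C:|\Psi|^2>1/x_0\}$, and $x=|\Psi|^{-2}$ there. Tensors and spinors on $X_0$ thereby become equivariant functions on this part of $\mathcal C$.

The Euclidean metric of $\mathcal C$ is comparable to $x^{-1}\big((dx/x)^2+g_Q\big)$. Let $\vartheta=(\vartheta^k)$ be the solder form of $P_0$, and put $\zeta_{ij}=Z_{ijk}\vartheta^k$. Relative to $(dx/x)^2+g_Q$ we have $\vartheta=O(x^{-1})$ and $\zeta=O(1)$. In Euclidean norms this gives
$$|\Theta|\le Cx^{1/2},\quad |d\Theta|\le Cx,\quad |\vartheta|\le Cx^{-1/2},\quad |\zeta|\le Cx^{1/2},\quad |d\zeta|\le Cx .\tag{3.8}$$

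We also note that
$$\Psi,\ \ c_i\Psi,\ \ \Theta_i(\Psi)\ \in\ T_\Psi\mathcal C .\tag{3.9}$$
Indeed, in an adapted frame $c_0\Psi=\Psi$ is radial, and $c_a\Psi=c_ac_0\Psi$ is tangent to the $G$-orbit. Moreover $\Theta_i+\frac12c_i\Psi=\nabla_i^b\Phi_0$ is the image of a horizontal vector under $d\Phi_0$.

For $\Phi\in\mathbb V\setminus\{0\}$ let
$$u(\Phi)=\operatorname{dist}(\Phi,\mathcal C)^2/|\Phi|^2\in[0,1].$$
Taylor's theorem, (3.5) and homogeneity give
$$\operatorname{dist}(\Psi'-\Psi,T_\Psi\mathcal C)\le C|\Psi'-\Psi|^2/|\Psi|\qquad(\Psi,\Psi'\in\mathcal C).$$
So $\mathcal C$ has a conical tubular neighbourhood, of a width determined by this constant. We fix
$$0<\delta\le(1-\theta^2)/12\tag{3.10}$$
so small that the following holds on $\{u<3\delta\}$. The nearest point projection $\pi$ onto $\mathcal C$ is smooth and equivariant. With $\Psi=\pi(\Phi)$ and $\eta=\Phi-\Psi\perp T_\Psi\mathcal C$,
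$$\|d\pi\|\le2,\qquad |d\pi(z)-z|\le C\frac{|\eta|}{|\Psi|}|z|\quad\text{for }z\in T_\Psi\mathcal C .\tag{3.11}$$
These bounds follow from the formula $d\pi=(1-\mathrm{II}_\eta)^{-1}\circ\operatorname{pr}_{T_\Psi\mathcal C}$, where $\mathrm{II}_\eta$ is the shape operator of $\mathcal C$.

## 4. Tuples with values in the cone

Let $\Psi$ be a tuple on an open subset of $X$, with values in $\mathcal C$ and $|\Psi|^2>1/x_0$. Then $\Phi_0^{-1}\circ\Psi:P\to P_0$ is a morphism of principal bundles. It covers a smooth map $f$ to $X_0$, which need not be an immersion. It identifies $TX$ isometrically with $f^*TX_0$, and it identifies the spinor bundles. We use it to pull back $x,V,v,S,\rho_b,\Theta,Z$ without changing notation.

Let $\nabla'$ be the pulled-back connection. Define a one-form $\omega$ with values in skew endomorphisms, an endomorphism $E$ of $TX$, and a tuple-valued one-form $\xi$ by
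$$\nabla=\nabla'+\omega,\qquad df=1+E,\qquad \xi=\tilde\nabla\Psi-\Theta .$$
With $E_{ki}=\langle Ee_i,e_k\rangle$ we have
$$\xi_i=\nabla_i\Psi-\nabla^b_i\Phi_0=\hat\omega_i\Psi+E_{ki}\nabla^b_k\Phi_0\in T_\Psi\mathcal C .\tag{4.1}$$
Thus $\omega_i$ and $Ee_i=\vartheta(\xi_i)$ are the vertical and horizontal parts of $\xi_i$. In particular $|E|\le Cx^{-1/2}|\xi|$.

The chain rule gives $(\nabla_i\Theta)_j=(\nabla^b_i\Theta)_j+d\Theta_j(\xi_i)$. Applying (2.1) on $X_0$, we obtain on $X$
$$\mathcal R\Theta=\tfrac14\rho_b\Psi-c_{ij}\,d\Theta_j(\xi_i).\tag{4.2}$$

Define the vector fields
$$\tau=\omega_je_j,\qquad U=2V\tau-2\big((\operatorname{tr}E)v-Ev\big).$$
The next lemma is a moving-frame version of the mass identity of [CH]; compare [N].

**Lemma 4.1.** *We have*
$$\operatorname{div}U=V(\rho-\rho_b)+2\langle S,E\rangle+q(\omega,E).$$
*Here $q$ is a homogeneous quadratic polynomial whose coefficients depend only on the value of $\Psi$ and are bounded by $CV$.*

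*Proof.* Write $\equiv$ for equality modulo homogeneous quadratic terms in $(\omega,E)$. The curvature of $\nabla'$ is
$$R^b(df\,e_i,df\,e_j)=R^g(e_i,e_j)-(\nabla_i\omega)_j+(\nabla_j\omega)_i+[\omega_i,\omega_j].$$
Contracting gives $2\operatorname{div}\tau\equiv R_g-R_b-2\langle\operatorname{Ric}_b,E\rangle$. Since $\nabla_iV=\langle v,df\,e_i\rangle$,
$$\operatorname{div}(2V\tau)\equiv V(\rho-\rho_b)-2V\langle\operatorname{Ric}_b,E\rangle+2\langle v,\tau\rangle .$$

Both Levi-Civita connections are torsion-free, so
$$(\nabla_iE)e_j-(\nabla_jE)e_i=\omega_i\,df\,e_j-\omega_j\,df\,e_i .$$
Also $\nabla_iv=\operatorname{Hess}_bV(df\,e_i)+\omega_iv$. Hence
$$\begin{aligned}\operatorname{div}\big((\operatorname{tr}E)v-Ev\big)&=\langle(\nabla_vE)e_i-(\nabla_iE)v,e_i\rangle+\operatorname{tr}E\,\operatorname{div}v-\langle E\nabla_iv,e_i\rangle\\&\equiv\langle v,\tau\rangle+\langle(\Delta_bV)b-\operatorname{Hess}_bV,E\rangle .\end{aligned}$$
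Subtracting twice this from $\operatorname{div}(2V\tau)$ gives the identity. The coefficients of the omitted terms are linear in $V$, $v$, $\operatorname{Hess}_bV$ and $VR^b$, so they are bounded by $CV$. ∎

The choice of frame in Lemma 3.1 makes $q/4$ agree with Witten's quadratic form up to a small error.

**Lemma 4.2.** *Let $Y=\zeta_{ij}(\xi_j)e_i$. Then $\frac14U=w(\Psi,\xi)+Y$, and*
$$\big|\tfrac14\operatorname{div}U-\tfrac14\rho V-B(\xi)\big|\le C\big(x|\xi|^2+x^{n+1/2}\big).\tag{4.3}$$

*Proof.* By (3.2), $\langle\Psi,c_{ij}\hat\omega_j\Psi\rangle=-\frac12V\tau_i$. So (4.1) gives
$$w(\Psi,\xi)_i=\tfrac12V\tau_i-\langle\Phi_0,c_{ij}\nabla^b_k\Phi_0\rangle E_{kj}.$$
Adding $Y_i=Z_{ijk}E_{kj}$ proves the first claim.

By (2.1) and (4.2),
$$\operatorname{div}w(\Psi,\xi)=\tfrac14V(\rho-\rho_b)+B(\xi)+B(\Theta,\xi)+\langle\Psi,c_{ij}d\Theta_j(\xi_i)\rangle .$$

To compute $\operatorname{div}Y$ at a point, take a spin frame that is synchronous there and regard $\Psi$ as a map into $\mathcal C$. The vector $\nabla_j\Psi-e_j(\Psi)$ is vertical, and $\zeta$ vanishes on vertical vectors. So near the point
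$$Y_i=(\Psi^*\zeta_{ij})(e_j)-Z_{ijj}.$$
Since $\zeta_{ij}=-\zeta_{ji}$, and since $[e_i,e_j]=0$ at the point,
$$\operatorname{div}Y=\tfrac12\,d\zeta_{ij}(\nabla_i\Psi,\nabla_j\Psi)-dZ_{ijj}(\nabla_i\Psi).$$
Substitute $\nabla_i\Psi=\nabla_i^b\Phi_0+\xi_i$ and add the two divergences:
$$\tfrac14\operatorname{div}U-\tfrac14V(\rho-\rho_b)=\ell(\xi)+B(\xi)+\tfrac12d\zeta_{ij}(\xi_i,\xi_j).\tag{4.4}$$
Here $\ell$ is affine in $\xi$, with coefficients depending only on the value of $\Psi$.

At a given point and for a given value of $\Psi$, the vectors $\xi_i\in T_\Psi\mathcal C$ can be prescribed arbitrarily. So (4.4) and Lemma 4.1 describe the same polynomial in $\xi$. Comparing the terms of degree at most one gives $\ell(\xi)=\frac12\langle S,E\rangle$.

Finally, (1.1) and (3.8) give $V|\rho_b|\le Cx^{n+1/2}$, $|d\zeta|\le Cx$, and
$$|S||E|\le Cx^n|\xi|\le C(x|\xi|^2+x^{2n-1}).$$
Since $2n-1\ge n+\frac12$, this proves (4.3). ∎

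**Lemma 4.3.** *There is a smooth tuple $\Phi_1$ on $X$, supported in the end, with the following properties. Near infinity it takes values in $\mathcal C$, its map $f$ is the identity, and its $\xi$ is square integrable. The flux of its field $U$ through $\{x=t\}$ tends to $\mathfrak m\in(-\infty,\infty]$ as $t\to0$.*

*Proof.* The isometry $(b^{-1}g)^{1/2}:(TX,g)\to(TX,b)$ lifts to the spin frame bundles over the end. Pull back $\Phi_0$ by this lift and cut it off away from infinity. Up to errors bounded by $C|\gamma|(|\gamma|+|\nabla^b\gamma|)$, we have
$$E=-\tfrac12\gamma,\qquad \langle\omega_ie_j,e_k\rangle=\tfrac12(\nabla^b_j\gamma_{ik}-\nabla^b_k\gamma_{ij}),\qquad \tau=\tfrac12(\operatorname{div}_b\gamma-d\operatorname{tr}_b\gamma).$$
Thus $|\xi|^2\le CV(|\gamma|^2+|\nabla^b\gamma|^2)$, which is integrable by (1.3). Also $U=\mathbb U+o(x^n)$, and the $g$-flux of $U$ differs from the $b$-flux of $\mathbb U$ by $o(1)$.

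In Lemma 4.1 the term $V\rho$ is nonnegative and all the other terms are integrable. So the flux has a limit in $(-\infty,\infty]$. ∎

## 5. A pointwise inequality

Let $\Phi$ be any smooth tuple on $X$. Recall that $s=|\Phi|^2$, and write $u=u(\Phi)$.

### 5.1 The counterterm

On the open set $\{u<3\delta,\ s>2/x_0\}$ write $\Phi=\Psi+\eta$ with $\Psi=\pi(\Phi)$. Then $|\eta|^2=us$ and $x=|\Psi|^{-2}\in[1/s,2/s]$. Apply Section 4 to $\Psi$, and set
$$\Upsilon=\tilde\nabla\Phi-\Theta=\xi+\tilde\nabla\eta,\qquad T=\tfrac14U-w(\Psi,\tilde\nabla\Psi)-2w(\eta,\Theta).$$

**Lemma 5.1.** *On this set $|T|\le C(1+|\Upsilon|/|\Phi|)$, and*
$$\operatorname{div}T=B(\Upsilon)-B(\tilde\nabla\Phi)+\mathcal E,\qquad |\mathcal E|\le C\big(s^{-1}|\Upsilon|^2+u+s^{-n-1/2}\big).$$

*Proof.* We have $\nabla_i\Phi=\nabla^b_i\Phi_0+\Upsilon_i+\frac12c_i\eta$ and $\nabla_i\Psi=d\pi(\nabla_i\Phi)$. Therefore
$$\xi_i=d\pi\big(\Upsilon_i+\tfrac12c_i\eta\big)+(d\pi-1)\nabla_i^b\Phi_0 .$$
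Since $|\nabla^b\Phi_0|\le C|\Psi|$, (3.11) gives
$$|\xi|\le C(|\Upsilon|+|\eta|).\tag{5.1}$$
By Lemma 4.2, $T=Y-w(\Psi+2\eta,\Theta)$. The bound on $|T|$ now follows from (3.8) and (5.1).

Next, (2.1), (4.2) and $\eta\perp\Psi$ give
$$\operatorname{div}w(\Psi,\tilde\nabla\Psi)=B(\Theta+\xi)+\tfrac14\rho V,\qquad \operatorname{div}w(\eta,\Theta)=B(\Upsilon-\xi,\Theta)-\langle\eta,c_{ij}d\Theta_j(\xi_i)\rangle .$$
Combine these with (4.3). The terms containing $\rho$ cancel, and
$$B(\xi)-B(\Theta+\xi)-2B(\Upsilon-\xi,\Theta)=B(\Upsilon)-B(\Upsilon+\Theta).$$
The remainder is bounded by $C(x|\xi|^2+x|\eta||\xi|+x^{n+1/2})$. Now apply (5.1). ∎

### 5.2 Cutting off the counterterm

Fix smooth functions $\chi_1,\chi_2,\kappa:[0,\infty)\to[0,1]$ as follows.

* $\chi_1=1$ on $[0,\delta/2]$ and $\chi_1=0$ on $[\delta,\infty)$.
* $\chi_2=0$ on $[0,1]$ and $\chi_2=1$ on $[2,\infty)$.
* $\kappa$ is concave and nondecreasing, equals the identity on $[0,\delta]$, and is constant on $[2\delta,\infty)$.

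Then $0\le\kappa'\le1$ and $u\kappa'(u)\le\kappa(u)$. For a parameter $\lambda>2/x_0$ put
$$\chi=\chi_1(u)\chi_2(s/\lambda),\qquad \Theta^\chi=\chi\,\Theta(\pi\Phi),\qquad \Lambda=\tilde\nabla\Phi-\Theta^\chi,$$
$$p=\big(1+\sqrt{s/\lambda}\big)^{-1},\qquad \Pi=p^{2n+3}s,\qquad \kappa=\kappa(u).$$
Extended by zero, $\chi$ and $\Theta^\chi$ are smooth equivariant functions on all of $\mathbb V$. They vanish unless $s\ge\lambda$, and in that case $ps\ge\lambda/2$. By (3.8) and (3.11), as functions on $\mathbb V$ they satisfy
$$|d\chi|\le C/|\Phi|,\qquad |\Phi||\Theta^\chi|\le C\lambda^{-1}ps,\qquad \|d\Theta^\chi\|\le C\lambda^{-1}.\tag{5.2}$$

**Lemma 5.2.** *The field $W_1=w(\Phi,\tilde\nabla\Phi)+\chi T$ satisfies*
$$\operatorname{div}W_1\ge\tfrac14\rho s+|\Lambda|^2-|c\Lambda|^2-C\lambda^{-1}\big(|\Lambda|^2+\kappa s+\Pi\big).$$

*Proof.* Where $\chi=0$ we have $\nabla\chi=0$ and $\Lambda=\tilde\nabla\Phi$, so the claim follows from (2.1).

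Suppose $\chi>0$, so that $s\ge\lambda$ and $u\le\delta$. Since $\Upsilon=\Lambda-(1-\chi)\Theta$ and $\tilde\nabla\Phi=\Lambda+\chi\Theta$, Lemma 5.1 gives
$$\operatorname{div}W_1=\tfrac14\rho s+B(\Lambda)+\chi(1-\chi)B(\Theta)+\chi\mathcal E+\langle\nabla\chi,T\rangle .$$
Let $\mathbf 1$ be the indicator function of $\{0<\chi<1\}$. We have $|\Theta|\le C$ and $|\Upsilon|\le|\Lambda|+C\mathbf 1$. Since $|\nabla\Phi|\le|\Lambda|+C|\Phi|$, we also have $|\nabla\chi|\le C(1+|\Lambda|/|\Phi|)\mathbf 1$. So the last three terms are bounded in absolute value by
$$C\big(\lambda^{-1}|\Lambda|^2+u+s^{-n-1/2}+\mathbf 1\big).$$
Here $u=\kappa\le\lambda^{-1}\kappa s$ and $s^{-n-1/2}\le C_n\lambda^{-1}\Pi$. Where $0<\chi<1$, either $u\ge\delta/2$ or $\lambda\le s\le2\lambda$. In both cases $1\le C\lambda^{-1}(\kappa s+\Pi)$. ∎

### 5.3 Two Hardy inequalities

The fields $\kappa J$ and $p^{2n+2}J$ are $C^1$. As functions on $\mathbb V$ they are smooth away from $0$, and their differentials tend to zero at $0$.

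**Lemma 5.3.** *For $\lambda$ sufficiently large, independently of $X$ and $\Phi$,*
$$\operatorname{div}(\kappa J)\ge\tfrac12\kappa s-C_n|\Lambda|^2,\qquad \operatorname{div}(p^{2n+2}J)\ge\Pi-C_n|\Lambda|^2 .$$

*Proof.* We may assume $\Phi\neq0$. Where $u<3\delta$, the gradient of $u$ on $\mathbb V$ is $\frac2s(\eta-u\Phi)$, and $|\eta-u\Phi|\le|\eta|$. Insert
$$\nabla_J\Phi=\tfrac12c(J)\Phi+\Theta^\chi(J)+\Lambda(J).$$
By (3.9), $\eta$ is orthogonal to $c(J)\Psi$ and to $\Theta^\chi(J)$. Using $|J|\le s$, we get
$$\begin{aligned}\nabla_Ju&=\tfrac1s\big(\langle\eta,c(J)\eta\rangle-u|J|^2\big)-\tfrac{2u}s\langle\Phi,\Theta^\chi(J)\rangle+\tfrac2s\langle\eta-u\Phi,\Lambda(J)\rangle\\&\ge-2us-2u|\Phi||\Theta^\chi|-2\sqrt{us}\,|\Lambda| .\end{aligned}$$
We have $u\kappa'\le\kappa$ and $\kappa'\sqrt u\le\sqrt\kappa$, and $\kappa'=0$ for $u\ge2\delta$. Together with (2.2), this gives everywhere
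$$\operatorname{div}(\kappa J)\ge(n-1)\kappa s-C_n\kappa|\Phi||\Theta^\chi|-C_n\sqrt{\kappa s}\,|\Lambda| .$$
Since $n\ge2$, the first claim follows from (5.2) and Young's inequality.

For the second claim put $F=p^{2n+2}$. Then $s\,dF/ds=-(n+1)(1-p)F$. By (2.2), and then by (5.2) for large $\lambda$,
$$\operatorname{div}(FJ)\ge F\big((n+1)ps-C_n|\Phi||\tilde\nabla\Phi|\big)\ge n\Pi-C_nF|\Phi||\Lambda| .$$
Since $F^2s\le\Pi$, Young's inequality finishes the proof. ∎

**Proposition 5.4.** *There are $\varepsilon=\varepsilon(n)\in(0,\frac14]$ and $\lambda_0$, independent of $X$ and $\Phi$, such that for all $\lambda\ge\lambda_0$ the field*
$$W=W_1+\varepsilon(\kappa+p^{2n+2})J$$
*satisfies*
$$\operatorname{div}W\ge\tfrac14\rho s+\tfrac12|\Lambda|^2+\tfrac\varepsilon2\Pi-|c\Lambda|^2 .$$

*Proof.* Choose $\varepsilon\le\frac14$ with $2\varepsilon C_n\le\frac14$, where $C_n$ is the constant of Lemma 5.3. Then choose $\lambda_0$ so large that Lemma 5.3 applies and $C\lambda_0^{-1}\le\varepsilon/2$ in Lemma 5.2. Add the inequalities. ∎

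By (5.2) we may enlarge $\lambda_0$ so that, for $\lambda\ge\lambda_0$,
$$2|\Phi||\Theta^\chi|\le s,\qquad \mathcal N(\Phi):=c\,\Theta^\chi(\Phi)\ \text{ is 1-Lipschitz on }\mathbb V .\tag{5.3}$$

## 6. Proof of Theorem 1

Fix $\lambda\ge\lambda_0$. We may assume $\mathfrak m<\infty$.

### 6.1 The boundary condition

Let $\nu$ be the unit normal of $\partial X$ pointing out of $X$. The Hermitian involutions $c(\nu)$ and $\Gamma_\nu=\sqrt{-1}\,\Gamma c(\nu)$ anticommute. Hence
$$\mathcal B=\theta\,c(\nu)+\sqrt{1-\theta^2}\;\Gamma_\nu$$
is a Hermitian involution. It anticommutes with $c(\nu)c(z)$ for every $z\in T\partial X$.

We impose $\mathcal B\Phi=-\Phi$. Conditions of this type, which interpolate between the chiral and MIT bag conditions, are due to Almaraz and de Lima [AL].

**Lemma 6.1.** *If $\mathcal B\Phi=-\Phi$ on $\partial X$, then $\langle W,\nu\rangle\le-\frac14(n-H_0)s$ there.*

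*Proof.* Taking anticommutators with $\mathcal B$ gives
$$\langle J,\nu\rangle=-\theta s,\qquad \langle\Phi,\Gamma_\nu\Phi\rangle=-\sqrt{1-\theta^2}\,s .$$
By (3.2), $\langle\Psi,\Gamma_\nu\Psi\rangle=0$ for every $\Psi\in\mathcal C$. If $\Phi\ne0$ and $u<3\delta$ at a boundary point, then
$$\sqrt{1-\theta^2}\,s=|\langle\Phi+\Psi,\Gamma_\nu\eta\rangle|\le2\sqrt u\,s .$$
This contradicts (3.10). Hence $\chi=0$ on $\partial X$.

Let $e_1,\dots,e_n$ be tangent to $\partial X$. The connection $\nabla^\partial_a=\nabla_a+\frac12c(\nu)c(\nabla_a\nu)$ makes $\mathcal B$ parallel. Since $H=-\operatorname{div}_{\partial X}\nu$,
$$\langle w(\Phi,\tilde\nabla\Phi),\nu\rangle=-\langle\Phi,c(\nu)c_a\nabla^\partial_a\Phi\rangle+\tfrac12Hs+\tfrac n2\langle J,\nu\rangle=\tfrac12(H-n\theta)s .$$
The first term vanishes because $c(\nu)c_a\nabla_a^\partial\Phi$ lies in the $+1$ eigenspace of $\mathcal B$. Finally, $H-n\theta\le-\frac12(n-H_0)$ and $\langle J,\nu\rangle\le0$. ∎

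### 6.2 A nonlinear Dirac equation

Let $\mathscr D$ be the space of smooth compactly supported tuples $\sigma$ with $\mathcal B\sigma=-\sigma$ on $\partial X$.

**Lemma 6.2.** *There are $\sigma_l\in\mathscr D$ such that the tuples $\Phi=\Phi_1+\sigma_l$ satisfy $\|c\Lambda\|_{L^2(X)}\to0$.*

*Proof.* Put $\mathcal D=c\tilde\nabla=c\nabla-\frac{n+1}2$, so that $c\Lambda=\mathcal D\Phi-\mathcal N(\Phi)$. As in [B], Green's formula gives for $\sigma\in\mathscr D$
$$-\int_X\langle\mathcal D\sigma,\sigma\rangle=\frac{n+1}2\int_X|\sigma|^2+\frac\theta2\int_{\partial X}|\sigma|^2 .$$
Hence $\|\mathcal D\sigma\|_{L^2}\ge\frac{n+1}2\|\sigma\|_{L^2}$.

We claim that $\mathcal D(\mathscr D)$ is dense in $L^2$. The boundary condition is local and elliptic, because $\mathcal B$ anticommutes with the boundary symbol $c(\nu)c(z)$. For such conditions on a complete manifold with compact boundary, a weak $L^2$ solution of the homogeneous adjoint problem is smooth up to the boundary and satisfies the adjoint boundary condition [BB, Theorems 4.6, 4.9, 4.10, 4.15].

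So any $\psi\in L^2$ orthogonal to $\mathcal D(\mathscr D)$ is smooth and satisfies
$$c\nabla\psi=-\tfrac{n+1}2\psi,\qquad \mathcal B\,c(\nu)\psi=c(\nu)\psi\ \text{ on }\partial X .$$
Then $\operatorname{div}J(\psi)=-(n+1)|\psi|^2$ and $\langle J(\psi),\nu\rangle=\theta|\psi|^2\ge0$. By completeness there are compactly supported cutoffs $0\le\beta_l\le1$ with $\beta_l\to1$ and $\sup|\nabla\beta_l|\to0$. Integrating $\operatorname{div}(\beta_lJ(\psi))$ gives
$$(n+1)\int\beta_l|\psi|^2\le\int|\nabla\beta_l||\psi|^2\to0 .$$
So $\psi=0$, which proves the claim.

The inverse of $\mathcal D|_{\mathscr D}$ therefore extends to an operator $\mathcal G:L^2\to L^2$ of norm at most $2/(n+1)<1$. Near infinity $\mathcal D\Phi_1-\mathcal N(\Phi_1)=c\xi$. So $\mathcal D\Phi_1-\mathcal N(\Phi_1)\in L^2(X)$ by Lemma 4.3. By (5.3), the map
$$\varphi\mapsto\mathcal N(\Phi_1+\mathcal G\varphi)-\mathcal D\Phi_1$$
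is a contraction of $L^2$.

Let $\varphi$ be its fixed point, and choose $\sigma_l\in\mathscr D$ with $\mathcal D\sigma_l\to\varphi$. Then $\sigma_l\to\mathcal G\varphi$. Hence $\mathcal D(\Phi_1+\sigma_l)-\mathcal N(\Phi_1+\sigma_l)\to0$ in $L^2$. ∎

### 6.3 Conclusion

Let $\Phi=\Phi_1+\sigma_l$. It vanishes outside the union of the end and a compact set. Near infinity $\Phi=\Phi_1$, so there $s=1/x$, $\eta=0$, $\kappa=0$ and $\chi=1$. Thus near infinity
$$W=\tfrac14U+\varepsilon p^{2n+2}J .$$
As $x\to0$ we have $p^{2n+2}\sim(\lambda x)^{n+1}$. The normal component of $J$ is asymptotic to $x^{-1}$, and the area of a level set of $x$ is asymptotic to $x^{-n}|M|$. By Lemma 4.3, the flux of $W$ at infinity is therefore
$$\tfrac14\mathfrak m+\varepsilon\lambda^{n+1}|M|.$$
Integrate Proposition 5.4, using $\rho\ge0$, $\varepsilon\le\frac14$ and Lemma 6.1:
$$\int_X\big(2|\Lambda|^2+2\varepsilon\Pi\big)+(n-H_0)\int_{\partial X}s\ \le\ \mathfrak m+\lambda^{n+1}|M|+4\|c\Lambda\|_{L^2}^2 .\tag{6.1}$$
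Letting $l\to\infty$ already gives $\mathfrak m\ge-\lambda^{n+1}|M|$.

It remains to extract the area term. By (2.2) and (5.3), $|\nabla s|\le3s+|\Lambda|^2$. On $\{\lambda\le s\le2\lambda\}$ we have $s\le C_n\Pi$. By Sard's theorem, for almost every $t\in(\lambda,2\lambda)$ the set $\Omega_t=\{s\ge t\}$ is admissible in the definition of $A$. The coarea formula gives
$$\lambda A\le\int_\lambda^{2\lambda}|\partial\Omega_t|\,dt\le\int_{\{\lambda\le s\le2\lambda\}}|\nabla s|+\int_{\partial X}s\le C_n\int_X\big(\Pi+|\Lambda|^2\big)+\int_{\partial X}s .$$
Combine this with (6.1) and let $l\to\infty$. We obtain a constant $K=K(n,H_0)>0$ with
$$\mathfrak m\ge K\lambda A-\lambda^{n+1}|M|\qquad\text{for every }\lambda\ge\lambda_0 .$$
Put $\lambda_1=(KA/(2|M|))^{1/n}$ and take $\lambda=\max\{\lambda_0,\lambda_1\}$. Then
$$\frac{\mathfrak m}{|M|}\ge2\lambda\lambda_1^n-\lambda^{n+1}\ge\lambda_1^{n+1}-\lambda_0^{n+1}.$$
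This is Theorem 1, with $K_1=(K/2)^{(n+1)/n}$ and $K_2=\lambda_0^{n+1}$. ∎

## 7. Proof of Theorem 2

The substitution $(h,k,r,V)\mapsto(r_0^{-2}h,\,r_0^2k,\,r_0r,\,r_0V)$ leaves $b$ unchanged. It multiplies both $\mathfrak m/|M|$ and $(A/|M|)^{(n+1)/n}$ by $r_0^{n+1}$. So we may assume $r_0=1$. We must show that $\lambda_0$ can be chosen to depend only on $n$ and $H_0$.

Sections 3–5 use only Euclidean norms and operator norms on $\mathbb V$, so the number $N$ enters no estimate. Apart from $n$ and $\theta$, the constants there depend only on three things:

* $x_0$ and the bounds for the background in local charts;
* bounds for finitely many derivatives of $\Xi$;
* the constant in (3.5).

We check that each is controlled by $n$.

**The background.** The metric $h$ is Einstein with $|\sec_h|\le1$ and injectivity radius at least $1$. Standard elliptic estimates bound each covariant derivative of its curvature in terms of $n$ and the order. So on balls of radius $\frac12$, in normal coordinates and radially parallel spin frames, the metric and connection coefficients have uniformly bounded derivatives. Since $|k|\le1$, the background (1.2) satisfies (1.1) uniformly, with $x_0=\frac12$, $S=0$ and $\rho_b=0$.

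**Derivatives of $\Xi$.** In Lemma 3.1 take a maximal $\frac18$-separated set $\{o_\alpha\}$. Let $O_\alpha=B(o_\alpha,\frac12)$, with the coordinates and frames just described. By volume comparison this cover has multiplicity at most $C_n$. Choose the $\mu_\alpha$ with uniformly bounded derivatives and with $\mu_\alpha\ge1/C_n$ on $B(o_\alpha,\frac14)$.

The functions $\ell_\beta$ and $\iota_\alpha$ then have uniformly bounded derivatives, and we may take $D=C_n$. Near any point at most $C_n$ entries of $\phi$ are nonzero. Hence each derivative of $\Xi$ is bounded in terms of $n$ and its order.

**The constant in (3.5).** Let $q\in Q$ lie over $B(o_\alpha,\frac14)$. The block $\phi^\alpha$ of $\Xi(q)$ has norm at least $1/C_n$. Suppose $\varrho=|\Xi(q)-\Xi(q')|$ is less than half this lower bound. Then the same block of $\Xi(q')$ is nonzero, so $q'$ lies over $O_\alpha$. By (3.3), the base points of $q$ and $q'$ are at distance at most $C_n\varrho$.

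Move $q'$ horizontally, over a shortest geodesic, to a point $q''$ in the fibre of $q$. Then $|\Xi(q)-\Xi(q'')|\le C_n\varrho$, and (3.4) gives $\operatorname{dist}(q,q'')\le C_n\varrho$. Hence $\operatorname{dist}(q,q')\le C_n\varrho$. This proves (3.5) with a constant depending only on $n$.

Therefore $\lambda_0\le C(n,H_0)$, and Theorem 2 follows. ∎

Corollary 3 is the case $n=2$, $H_0=0$, $r_0=\min\{1,\operatorname{inj}M\}$, together with $|M|=2\pi|\chi(M)|$.
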